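\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\eps}{\varepsilon}

\title{On the Aschbacher--Guralnick conjecture\\ for large finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aschbacher and Guralnick conjectured that a finite group has fewer
conjugacy classes of maximal subgroups than conjugacy classes of
elements. We prove this for all but finitely many finite groups. For a
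nonsolvable group with $k$ conjugacy classes we show that the difference
is at least $(2-o(1))\sqrt{k}$, and that the constant $2$ is best
possible.
\end{abstract}

\section{Introduction}

Let $G$ be a finite group and $M$ a maximal subgroup of $G$. The core $K$
of $M$ is the largest normal subgroup of $G$ contained in $M$. The
quotient $G/K$ is primitive, i.e., it has a maximal subgroup with trivial
core. The socle of a primitive group is either a power of a nonabelian
simple group or an elementary abelian group $V$. In the second case the
group is called affine. It then has the form $V\rtimes H$ with $H$
faithful and irreducible on $V$, and its classes of core-free maximal
subgroups correspond to the elements of $H^1(H,V)$.

Wall \cite{Wall} asked whether $G$ always has fewer than $|G|$ maximal
subgroups, and showed that this is so for solvable $G$. The answer in
general is negative, because first cohomology groups can be large (cf.
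\cite{GHPS}, \cite{Lu2}). Polynomial bounds do hold (cf. \cite{LPS},
\cite{LuMS}). A companion problem concerns the number $m(G)$ of conjugacy
classes of maximal subgroups. Denote by $k(G)$ the number of conjugacy
classes of $G$. The following conjecture dates from 1984 and is due to
Aschbacher and Guralnick \cite{AG}:

\begin{conjecture}\label{ag}
For every finite group $G$ we have $m(G)<k(G)$.
\end{conjecture}

Aschbacher and Guralnick proved the conjecture for solvable groups. For
almost simple groups, Guralnick, Larsen and Tiep \cite{GLT}, building on
work of Liebeck, Martin and Shalev \cite{LMS}, proved that
$m(G)=O((\log|G|)^3)$. This gives the conjecture for almost simple groups
of large order. As far as we know these are the strongest earlier results.

Our starting point is the work of Guralnick and Xu \cite{GX} on a relative
form of Wall's problem. They count maximal subgroups by attaching to them
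independent vectors in permutation modules. A normal subgroup which lies
in one maximal subgroup and not in another separates the corresponding
modules. This reduces their problem to primitive groups, and they single
out $H^1(H,V)$ as the first obstacle beyond the solvable case (cf. \S2 of
\cite{GX}). They do not consider Conjecture \ref{ag}, but the same
separation applies to it: we match the maximal subgroups with core $K$
against the irreducible characters with kernel $K$. What is then needed is
a comparison between $|H^1(H,V)|$ and the number of faithful irreducible
characters of $V\rtimes H$, and this comparison is our main step.

There is no room to spare in it. Let $q\geq4$ be even and consider
$ASL_2(q)=\F_q^2\rtimes SL_2(q)$. The cohomology group has order $q$. On
the other hand $SL_2(q)$ is transitive on the nontrivial characters of
$\F_q^2$, with abelian stabilizers of order $q$, so there are exactly $q$
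faithful irreducible characters.

In \S\ref{nonabsection} we make the reduction to primitive groups and
treat those with nonabelian socle. In \S\ref{cohsection} we prove the
cohomological comparison for simple groups (cf. Th. \ref{simpleth}). The
idea is to find an abelian $p'$-subgroup whose fixed space bounds the
cohomology from above and the number of characters from below. In
\S\ref{affinesection} we deduce that, among large nonsolvable affine
groups, only the groups $ASL_2(q)$ come close to equality (cf. Th.
\ref{affineth}).

In \S\ref{mainsection} we put the primitive quotients together. A large
group may have many small primitive quotients, about which we know
nothing, and these have to be paid for by other characters. The result
(cf. Th. \ref{main}) is that
$$
k(G)-m(G)\geq(2-o(1))\sqrt{k(G)}
$$
for nonsolvable $G$ as $|G|\to\infty$, where the constant $2$ is sharp. In
particular {\it Conjecture \ref{ag} holds for all but finitely many finite
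groups.} We do not prove that the finite set of possible exceptions is
empty (cf. Remark \ref{left}). Our proofs depend on the classification of
finite simple groups.

\section{Primitive groups with nonabelian socle}\label{nonabsection}

In this section we separate maximal subgroups by their cores and deal with
the primitive groups which are not affine. For a finite group $P$, let
$m^*(P)$ be the number of conjugacy classes of core-free maximal
subgroups, and let $k^*(P)$ be the number of faithful irreducible complex
characters.

\begin{lemma}\label{cores}
Summing over the normal subgroups $K$ of $G$, we have
$$
m(G)=\sum_K m^*(G/K),\qquad k(G)=\sum_K k^*(G/K).
$$
If $G$ is solvable, then $m(G)\leq k(G)-1$.
\end{lemma}

\begin{proof}
The two formulas are clear. If $M$ is a core-free maximal subgroup of $P$,
then every nontrivial normal subgroup is transitive on $P/M$. So the
nonprincipal constituents of the permutation character are faithful, and
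$k^*(P)\geq1$. If $P$ is also solvable, then its core-free maximal
subgroups are conjugate, so $m^*(P)=1$. Finally, $K=G$ contributes only to
the second sum.
\end{proof}

We will use the following facts about a nonabelian simple group $T$.
\begin{itemize}
\item[(S1)] $\Out(T)$ is solvable, of order $O(\log|T|)$ (cf. \S5.1 of
\cite{KL}).
\item[(S2)] $k(T)$ grows faster than every power of $\log|T|$. For
alternating groups one counts partitions, and for groups of Lie type one
counts semisimple classes (cf. \S3.7 of \cite{Carter}).
\item[(S3)] If $T\leq X\leq\Aut(T)$, then $m^*(X)=O((\log|T|)^3)$
\cite{GLT}.
\end{itemize}

The next lemma is a numerical form of the analysis of Aschbacher and Scott
\cite{AS}. Diagonal subgroups are counted by automorphisms, as in \S4 of
\cite{GX}.

\begin{lemma}\label{onan}
Let $P$ be primitive with socle $N=T_1\times\dots\times T_t$, where
$T_i\cong T$ is nonabelian simple. Let $X\leq\Aut(T_1)$ be the group
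induced by $J=N_P(T_1)$. If $N$ is a minimal normal subgroup, then
$m^*(P)\leq m^*(X)+2t^2|\Out(T)|$. Otherwise $m^*(P)\leq t|\Out(T)|$.
\end{lemma}

\begin{proof}
Let $M$ be a core-free maximal subgroup, so that $MN=P$. Put $D=M\cap N$,
and let $Y$ be the image of $M\cap J$ in $X$. If $N$ is not minimal
normal, then it is the product of two minimal normal subgroups, both
complemented by $M$, and so $D$ projects onto every $T_i$. If $N$ is
minimal normal and $Y=X$, then the projection of $D$ to $T_1$ is normal,
so either $D$ projects onto every $T_i$ or $D=1$. This leaves three cases.

Suppose that $D$ projects onto every $T_i$. Then $D$ is a product of full
diagonal subgroups and $M=N_P(D)$. There are $j\neq1$ and an isomorphism
$\phi:T_1\to T_j$ with $D\leq D_{j,\phi}=\{x\in N: x_j=\phi(x_1)\}$. By
maximality of $M$, the group $D$ is the intersection of the $M$-conjugates
of $D_{j,\phi}$. So the supports of the diagonal factors of $D$ are the
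components of the graph whose edges are the $P$-images of $(1,j)$. Since
$P=MN$, the isomorphism along each edge is determined, up to inner
automorphisms, by the class of $\phi$ modulo inner automorphisms. Inner
automorphisms along a spanning forest can be removed by conjugating in
$N$. Hence there are at most $t|\Out(T)|$ classes of such $M$.

Suppose that $N$ is minimal normal and $Y\neq X$. Choose a maximal
subgroup $Y_0\geq Y$ of $X$. It is core-free, because $YT_1=X$. The group
$P$ acts on the sections of the map $P\times_J(X/Y_0)\to P/J$, and $N$ is
transitive on them. Since $M$ is transitive on $P/J$ and $M\cap J$ fixes a
point of $X/Y_0$, the group $M$ fixes a section. So $M$ is the stabilizer
of that section. Its class is therefore determined by the class of $Y_0$,
which gives at most $m^*(X)$ classes.

Suppose that $N$ is minimal normal, $Y=X$ and $D=1$. Then $M$ defines an
epimorphism $J/N\cong M\cap J\to X$. By Th. 2 of \cite{AS}, the class of a
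complement $M$ to $N$ is determined by the class of the image of $M\cap J$
in $J/T_2\cdots T_t$. Hence it is determined by this epimorphism, taken up
to inner automorphisms of $T_1$. The kernel of the epimorphism is the
centralizer of a nonabelian chief factor of $J/N$. By (S1) a chief series
of $J/N$ has at most $\log_2t!\leq t^2$ such factors. Each kernel gives at
most $|\Aut(X)|/|T|\leq|\Out(T)|$ classes.
\end{proof}

\begin{theorem}\label{nonabth}
For primitive groups $P$ with nonabelian socle, $m^*(P)/k^*(P)\to0$ as
$|P|\to\infty$.
\end{theorem}

\begin{proof}
Let $\kappa$ be the number of orbits of $\Aut(T)$ on $\Irr(T)$. Then
$\kappa\geq4$, since a nonsolvable group has at least four character
degrees (Th. 12.15 of \cite{Is}). By (S1)--(S3), as $|T|\to\infty$ we have
$\kappa\to\infty$, and both $m^*(X)$ and $|\Out(T)|$ are $o(\kappa)$. In
particular $t\kappa\to\infty$ with $|P|$.

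A character of $N$ which is nontrivial on each minimal normal subgroup of
$P$ lies only under faithful irreducible characters of $P$. If $t=1$, this
gives $k^*(P)\geq\kappa-1$, and we are done since $P=X$. If $N$ is minimal
normal and $t\geq2$, then counting multisets of $\Aut(T)$-orbits gives
$$
k^*(P)+1\geq\prod_{i=1}^{\kappa-1}\frac{t+i}{i}
\geq\frac{t^3}{6}\prod_{i=4}^{\kappa-1}\frac{2+i}{i}
\geq\frac{t^3\kappa^2}{120}.
$$
If there are two minimal normal subgroups, the same count in each of them
gives $k^*(P)\geq(t(\kappa-1)/2)^2$. In both cases Lemma \ref{onan} shows
that $m^*(P)/k^*(P)=O(1/(t\kappa))$.
\end{proof}

\section{First cohomology of simple groups}\label{cohsection}

In this section we will prove Theorem \ref{simpleth}. All modules are
finite and are taken over a prime field $\F_p$. We write $V^A$ for the
fixed points of $A$ on $V$, and $V_A=V/[V,A]$. These have the same order
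when $A$ is a $p'$-group.

\begin{definition}
For an $H$-module $V$, let $f(H,V)=k(V\rtimes H)-k(H)$ be the number of
irreducible characters of $V\rtimes H$ which are nontrivial on $V$.
\end{definition}

\begin{lemma}\label{flemma}
For $g\in H$, let $n_g$ be the number of orbits of $C_H(g)$ on the nonzero
fixed points of $g$ in $V^*$.\par
(1) $f(H,V)$ is the sum of the $n_g$ over the classes of $H$.\par
(2) If $g\in A\leq C_H(g)$, then $n_g\geq(|V_A|-1)/|C_H(g):A|$. In
particular $f(H,V)\geq(|V|-1)/|H|$.\par
(3) If $T\leq H$ and $W$ is a quotient of the $T$-module $V$, then
$f(H,V)\geq f(T,W)/|H:T|$.\par
(4) If $Z\leq Z(H)$ acts trivially on $V$, then $f(H/Z,V)\geq f(H,V)/|Z|$.
\end{lemma}

\begin{proof}
By Clifford theory $f(H,V)=\sum k(H_\lambda)$, summed over the orbits of
nonzero $\lambda\in V^*$. This is the number of orbits on pairs
$(g,\lambda)$ with $g\lambda=\lambda\neq0$, which gives (1). There are
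$|V_A|$ vectors in $V^*$ fixed by $A$, and each lies in a $C_H(g)$-orbit
of length at most $|C_H(g):A|$. This gives (2). Finally
$$
f(H,V)=\frac1{|H|}\sum_{gh=hg}\bigl(|V_{\langle g,h\rangle}|-1\bigr)
$$
by orbit counting, which gives (3) and (4).
\end{proof}

To bound cohomology we normalize cocycles on a $p'$-subgroup, a device of
Alperin and Gorenstein \cite{AlG}. If $R$ is a $p'$-subgroup of $D$, let
$c(D,R;W)$ be the number of $1$-cocycles $D\to W$ which vanish on $R$.

\begin{lemma}\label{cocycle}
(1) $c(D,R;W)=|H^1(D,W)|\,|W^R|/|W^D|$, and this is at most the product of
the numbers $c(D,R;Y)$ over the composition factors $Y$ of $W$.\par
(2) If a cocycle $\zeta$ vanishes on $R$, and $g$ normalizes a subgroup
$R_0\leq R$, then $\zeta(g)\in W^{R_0}$.\par
(3) Suppose that $W^D=0$, and that $D$ is generated by subgroups
$D_i\geq R$ together with $j\geq0$ elements normalizing $R$. Then
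$|H^1(D,W)|\leq|W^R|^{j-1}\prod_i c(D_i,R;W)$.
\end{lemma}

\begin{proof}
Since $H^1(R,W)=0$, every class contains a cocycle vanishing on $R$. The
coboundaries vanishing on $R$ come from $W^R$. The group of cocycles
vanishing on $R$ is a left exact functor of $W$. This proves (1). For
$x\in R_0$ we have $x\zeta(g)=\zeta(xg)=\zeta(g\cdot g^{-1}xg)=\zeta(g)$,
which is (2). A cocycle is determined by its values on generators, so (3)
follows.
\end{proof}

We first treat classical groups of large dimension, over any finite field.

\begin{lemma}\label{largerank}
Let $T$ be a classical simple group in characteristic $p$, with natural
module of sufficiently large dimension $n$. If $W$ is an irreducible
$\F_pT$-module with $H^1(T,W)\neq0$, then
$f(T,W)\geq(\log|T|)^3|H^1(T,W)|$.
\end{lemma}

\begin{proof}
Let $\hat T$ be the corresponding group $SL$, $SU$, $Sp$ or $\Omega$ on
the natural module $V=\F_Q^n$. Here $Q=q^2$ in the unitary case and $Q=q$
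otherwise. Put $b=\lceil n^{1/3}\rceil$ and write
$$
V=V_0\perp V_1\perp\dots\perp V_l,\qquad l\ \text{odd},\quad\dim V_0\leq4b.
$$
For $i\geq1$ the space $V_i=F_i\oplus F_i'$ is the sum of a dual pair of
totally singular $b$-spaces. In the linear case the sum is just a direct
sum, and $V_i=F_i$.

Let $R_i\leq SL(F_i)$ be the norm one subgroup of $\F_{Q^b}^*$, acting
dually on $F_i'$ and trivially on the other $V_j$. Put
$R=R_1\cdots R_l$ and $R_0=R_3\cdots R_l$. As $l$ is odd, some
$w\in\hat T$ normalizes $R$, fixes $V_0$ and permutes $V_1,\dots,V_l$
cyclically.

Let $S\leq\hat T$ be the quasisimple classical group on
$Y=V_0\perp V_1\perp V_2$. Every nontrivial element of a finite simple
group belongs to a generating pair \cite{GK}, so $S=\langle R_1,g\rangle$
for some $g$. The conjugates of $S$ under $\langle w\rangle$ contain the
root subgroups for a set of simple roots and their negatives. Hence
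$\hat T=\langle R,w,g\rangle$. Since $g$ centralizes $R_0$, Lemma
\ref{cocycle} gives $c(\hat T,R;W)\leq|W^R|\,|W^{R_0}|$, and so
$$
1<|H^1(T,W)|\leq|W^{R_0}|.
$$

Call $x=(x_3,\dots,x_l)\in R_0$ good if its eigenvalues on
$V_3\perp\dots\perp V_l$ are distinct and different from $1$. Choose the
$x_i$ in turn. Each must avoid at most $n$ earlier eigenvalues, and the
solutions in $\F_{Q^b}^*$ of at most $4b$ nontrivial equations
$x^{q^j\pm1}=1$. Such an equation has at most $Q^{b/2}+1$ solutions. So
there are at least $(Q^{b-1}/2)^{l-2}$ good elements. At most $n^l$ of
them have a given characteristic polynomial.

The centralizer of a good $x$ preserves $Y$, and acts on each $F_i$ with
$i\geq3$ through $\F_{Q^b}^*$. Thus
$|C_{\hat T}(x):R_0|\leq Q^{l+64b^2}$. Lemma \ref{flemma}, with $A=R_0$,
now gives
$$
f(\hat T,W)\geq\frac{(Q^{b-1}/2)^{l-2}}{n^l\,Q^{l+64b^2}}\cdot
\frac{|W^{R_0}|}{2}\geq Q^{n/3}\,|H^1(T,W)|,
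$$
because $bl\geq n/2-2b$, while $b^2$ and $l\log n$ are $o(n)$. As
$|Z(\hat T)|\leq n$ and $\log|T|\leq n^2\log Q$, the lemma follows.
\end{proof}

In small rank the preceding argument loses too much. We replace $S$ by a
subgroup $SL_2$, for which more precise estimates are available.

\begin{lemma}\label{sl2}
Fix $C>0$, and let $Q$ be a power of $p$ which is large in terms of $C$.
Let $L=SL_2(Q)$, let $U$ be a Sylow $p$-subgroup, and let $R_L$ be a
cyclic subgroup of order $Q-1$ or $Q+1$. For an $\F_pL$-module $M$ with
$|M|\leq Q^C$, put
$$
z=|M^{R_L}|,\qquad c=c(L,R_L;M),\qquad
\psi=\max\{|M|/Q^3,\ |M_U|,\ Q(z-1)\}.
$$
(1) We have $zc\leq2Q\psi$.\par
(2) Either $c\leq\psi$, or else $z>1$ and $c\leq Q^2$.
\end{lemma}

\begin{proof}
Over $\overline{\F}_p$ an irreducible module is a tensor product of
Frobenius twists of the modules $L(a)$, $0\leq a<p$, of dimension $a+1$.
The Steinberg module is too large to occur in $M$. The weights of any
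other irreducible module are distinct integers, symmetric about $0$ and of
absolute value less than $Q-1$. So $R_L$ fixes a line if the dimension is
odd, and fixes only $0$ if it is even.

By Cor. 4.5 of \cite{AJL}, when $Q>9$ is not prime the irreducible modules
with $H^1\neq0$ are the twists of $L(p-2)\otimes L(1)^{(p)}$, and for them
$\dim H^1=1$. When $Q=p$ the only such module is $L(p-3)$, which is too
large. Hence a composition factor $Y$ of $M$ is of one of three kinds:
\begin{itemize}
\item[(a)] $Y$ is trivial, and $c(L,R_L;Y)=1$;
\item[(b)] $|Y|=Q^{2(p-1)}$, $Y^{R_L}=0$, and $c(L,R_L;Y)=|H^1(L,Y)|=Q$;
\item[(c)] $Y$ is nontrivial, $H^1(L,Y)=0$, and
$c(L,R_L;Y)=|Y^{R_L}|\leq|Y|^{1/3}$.
\end{itemize}
Let $b$ be the number of factors of kind (b), and let $z_1$ be the product
of the $|Y^{R_L}|$ over the factors of kind (c). Then
$$
c\leq Q^bz_1,\qquad |M|\geq zz_1^2Q^{2(p-1)b},\qquad z_1\leq z\leq\psi.
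$$

Let $p$ be odd. If $b\geq1$, then $\psi\geq zz_1^2Q^{4b-3}\geq zc$. If
$b=0$, then $c\leq z_1\leq\psi$, which is (2). In this case (1) is trivial
for $z=1$. For $z>1$ it follows from $\psi\geq Qz/2$ if $z_1\leq Q^2$, and
from $\psi\geq zz_1^2/Q^3$ if $z_1>Q^2$.

Let $p=2$. Then $z_1=1$, and the factors of kind (b) are natural modules.
Part (1) follows from $z\leq\psi$ if $b\leq1$, and from
$\psi\geq zQ^{2b-3}$ if $b\geq2$. Part (2) is clear if $b=0$ or $b\geq3$,
and also if $b\leq2$ and $z>1$. So let $b\in\{1,2\}$ and $z=1$, in which
case there is no trivial factor.

A tensor product of $j$ twists of the natural module has a field of
definition of order at least $Q^{1/j}$. So a factor of kind (c) has order
at least $Q^2$, and if there is one then $\psi\geq Q^{2b-1}\geq c$.
Otherwise an element of order $3$ has no nonzero fixed point on $M$. By
Higman's theorem (Th. 8.2 of \cite{Hi}) such a module is a direct sum of
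natural modules, and then $|M_U|=Q^b\geq c$.
\end{proof}

For the next three lemmas we fix a Lie type. Let $T=T(q)$ be the simple
group of that type, in characteristic $p$, with $q$ large. Write
$\hat T=\mathbf G^\sigma$ for its simply connected version, and let $r$ be
the rank of $\mathbf G$. Let $W$ be a nontrivial irreducible
$\F_pT$-module with $|W|\leq|T|^3$, and put
$$
f=f(T,W),\qquad H^1=H^1(T,W)=H^1(\hat T,W),\qquad E=\End_T(W).
$$
We write $a\gg b$ if $a/b$ is bounded below by a positive constant
depending only on the type. By Lemma \ref{flemma}(4) we may estimate $f$
in $\hat T$.

By Steinberg's theorem \cite{St}, $W\otimes_E\overline{\F}_p$ is a tensor
product of twists of nontrivial restricted modules. If there are $j$
factors, then $|E|\geq q^{1/j}$ (cf. \S5.4 of \cite{KL}). Thus
$|W|\geq q^{2^j/j}$, so $j$ is bounded, and
\begin{equation}\label{field}
|E|\geq q^{\delta_0}
\end{equation}
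for some $\delta_0>0$ depending only on the type.

Let $R=\mathbf T^\sigma$ be a maximal torus of $\hat T$. For
$\hat T=SU_{r+1}(q)$, $r\geq2$, we take the diagonal matrices with respect
to an orthonormal basis. In all other cases we take a Cartan subgroup. We
then write $\Phi$ for the relative root system, $\Delta$ for a base,
$U_\gamma$ for the root subgroups, and
$L_\gamma=\langle U_\gamma,U_{-\gamma}\rangle$.

Suppose that $r\geq2$ and that $T$ is not a Suzuki or Ree group. By a
{\it basic subgroup} we mean one of the $L_\gamma$ or, in the unitary
case, the group $SU_2(q)$ on a coordinate plane. A basic subgroup $L$ is
isomorphic to $SL_2(Q)$ with $Q\in\{q,q^2,q^3\}$, and $LR$ is the group of
fixed points of a $\sigma$-stable Levi subgroup of $\mathbf G$. Put
$$
R_0=C_R(L),\qquad R_L=R\cap L,\qquad M=W^{R_0}.
$$
Then $LR/R_0$ lies between $PSL_2(Q)$ and $PGL_2(Q)$, and
$|R_0|\gg q^r/Q$. Define $z$, $c$ and $\psi$ for the $L$-module $M$ as in
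Lemma \ref{sl2}. Clearly $|W^R|\leq z$, and by Lemma \ref{cocycle}(2)
\begin{equation}\label{restrict}
c(LR,R;W)\leq c.
\end{equation}
Note that $M^{R_L}$ and $M_U$ are vector spaces over $E$.

\begin{lemma}\label{transfer}
(1) $f\gg|R|\,(|W^R|-1)$.\par
(2) If $L$ is a basic subgroup and $M\neq0$, then $f\gg q^r\psi/Q$.
\end{lemma}

\begin{proof}
A conjugacy class of $\hat T$ meets $R$ in a bounded number of elements.
The centralizer in $\mathbf G$ of $x\in R$ is generated by $\mathbf T$ and
the root subgroups for the roots which are trivial on $x$ (cf. \S3.5 of
\cite{Carter}). The proportion of $x\in R$ killed by some root tends to
$0$ as $q\to\infty$. The other elements have centralizer $R$, so (1)
follows from Lemma \ref{flemma} with $A=R$. Taking instead $A=R_0R_L$,
which has index at most $2$ in $R$, we get $f\gg q^r(z-1)$.

A root outside the Levi subgroup is nontrivial on its connected center.
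Hence the proportion of $x\in R_0$ with $C_{\hat T}(x)=LR$ tends to $1$,
and these $x$ represent $\gg q^r/Q$ classes. For such an $x$, Lemma
\ref{flemma} with $A=R_0$ gives $n_x\geq(|M|-1)/Q^3$. If $1\neq u\in U$,
then $xu$ has semisimple part $x$ and centralizer $R_0U$, so
$n_{xu}\geq|M_U|-1$. Since $M_U\neq0$, this proves (2).
\end{proof}

We also need a bound by weight multiplicities, in the manner of Cline,
Parshall and Scott \cite{CPS}. Let $T$ be nonunitary. Let
$\bar U_\gamma$ be the Frattini quotient of $U_\gamma$, and put
$$
A_\gamma=|\Hom_R(\bar U_\gamma,W)|,\qquad
\Pi=\prod_{\gamma\in\Delta}A_\gamma.
$$
The number $A_\gamma$ is constant on the orbits of the Weyl group.

\begin{lemma}\label{weights}
Each $A_\gamma$ is a power of $|\bar U_\gamma|$, and
$$
|W|\geq|W^R|\prod_{\gamma\in\Phi}A_\gamma,\qquad
c(L_\gamma R,R;W)\leq A_\gamma,\qquad |H^1|\leq\Pi/|W^R|.
$$
\end{lemma}

\begin{proof}
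The group $\bar U_\gamma$ is the additive group of a field, on which $R$
acts as a multiplicative subgroup of bounded index. For large $q$ it is
therefore a nontrivial irreducible $\F_pR$-module, with that field as
endomorphism ring, and it is not isomorphic to its dual
$\bar U_{-\gamma}$. If $\gamma'\neq\pm\gamma$, then $R$ has different
kernels on $\bar U_\gamma$ and $\bar U_{\gamma'}$. So the $A_\gamma$ are
the orders of distinct nontrivial homogeneous components of the $R$-module
$W$. This proves the first two assertions.

Suppose that a cocycle on $L_\gamma R$ vanishes on $U_\gamma R$. This
subgroup has index prime to $p$, so the cocycle is the coboundary of a
vector $v$ fixed by $U_\gamma R$. The permutation module on the cosets of
$U_\gamma R$ is the sum of the trivial module and the Steinberg module of
$L_\gamma$, and the latter is larger than $W$. So $v$ is fixed by
$L_\gamma$, and the cocycle is zero. Thus
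$c(L_\gamma R,R;W)\leq c(U_\gamma R,R;W)$.

On a composition factor $Y$ of the $U_\gamma R$-module $W$ the group
$U_\gamma$ acts trivially, so
$c(U_\gamma R,R;Y)=|\Hom_R(\bar U_\gamma,Y)|$. The product of these
numbers is $A_\gamma$. The remaining assertions now follow from Lemma
\ref{cocycle}, since the $L_\gamma$ with $\gamma\in\Delta$ generate
$\hat T$.
\end{proof}

\begin{definition}\label{excdef}
A pair $(T,W)$ is exceptional if $\End_T(W)=\F_q$, $|H^1(T,W)|=q$, and one
of the following holds: $T=SL_2(q)$, $q$ is even and $|W|=q^2$;
$T=PSL_2(q)$, $q$ is a power of $3$ and $|W|=q^4$; or $T={}^2B_2(q)$ and
$|W|=q^4$.
\end{definition}

\begin{lemma}\label{fixedtype}
If $H^1\neq0$ and $(T,W)$ is not exceptional, then $f\gg q^\delta|H^1|$,
where $\delta>0$ depends only on the type.
\end{lemma}

\begin{proof}
{\it Case 1: $T=PSL_2(q)$.} As in the proof of Lemma \ref{sl2}, $|H^1|=q$
and $|W|=q^{2(p-1)}$. If $p\leq3$ the pair is exceptional. Otherwise
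$f\gg|W|/|T|\gg q^5$.

\smallskip
{\it Case 2: $r\geq2$, and $\mathbf G$ is neither $B_r$, $C_r$ or $F_4$
with $p=2$, nor $G_2$ with $p=3$.} Let $L$ be a basic subgroup. If $T$ is
nonunitary and has two root lengths, take $L=L_\gamma$ with $\gamma$
short. Thus $Q=q^2$ for ${}^2D_r$ and ${}^2E_6$, $Q=q^3$ for ${}^3D_4$,
and $Q=q$ otherwise.

The conjugates of $L$ under $N=N_{\hat T}(\mathbf T)$ generate $\hat T$.
In the unitary case this is the generation of $SU_{r+1}(q)$ by the groups
$SU_2(q)$ on coordinate planes. In the other cases it follows from the
commutator relations, by our assumption on $p$. The group $N/R$ is an
irreducible Weyl group, and so is generated by two elements. By Lemma
\ref{cocycle}(3), (\ref{restrict}) and Lemma \ref{sl2}(1),
$$
1<|H^1|\leq zc\leq2Q\psi.
$$
In particular $M\neq0$, and Lemma \ref{transfer} gives
$f\gg q^rQ^{-2}|H^1|$. This suffices unless $r=2$ or $T$ is of type
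${}^2D_4$ or ${}^3D_4$.

In these remaining types $L$ has two or three conjugates under $N$, and a
single element of $N$ permutes them transitively. So Lemma
\ref{cocycle}(3) gives the better bound $|H^1|\leq c(LR,R;W)\leq c$. If
$c\leq\psi$ we are done, because $q^r/Q\geq q$. Otherwise Lemma
\ref{sl2}(2) gives $|H^1|\leq Q^2$ and $z\geq|E|$, so that $f\gg q^r|E|$.
By (\ref{field}) this suffices when $q^r=Q^2$, that is, for all types
except ${}^3D_4$.

For ${}^3D_4$ we have $|H^1|\leq A_\gamma$, which is a power of $q^3$. If
$A_\gamma\leq q^3$, then the bound $f\gg q^4$ suffices. If
$A_\gamma\geq q^6$, then
$f\gg|W|/|T|\gg A_\gamma^6/q^{28}\geq q^2A_\gamma$.

\smallskip
{\it Case 3: $T=Sp_{2r}(q)$ with $q$ even and $r\geq3$.} Let $L_1$ and
$L_2$ belong to the roots $e_1-e_2$ and $2e_1$, and let $A_1$ and $A_2$ be
the corresponding numbers $A_\gamma$. Put $c_i=c(L_iR,R;W)\leq A_i$. The
group $T$ is generated by $L_1R$, $L_2R$ and an element normalizing $R$
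which permutes $e_1,\dots,e_r$ cyclically. So $1<|H^1|\leq c_1c_2$.

Since $|E|\leq q$, both alternatives of Lemma \ref{sl2}(2) give
$\psi\gg c|E|/q$. By Lemma \ref{transfer} we get $f\gg q^{r-2}|E|c_i$
whenever $c_i>1$. This suffices if $\min(c_1,c_2)\leq q^{r-2}$. Otherwise
$A_1,A_2\geq q^2$, and Lemma \ref{weights} gives
$$
\frac{f}{|H^1|}\gg\frac{A_1^{2r(r-1)-1}A_2^{2r-1}}{q^{2r^2+r}}
\geq q^{2r^2-r-4}\geq q.
$$

\smallskip
{\it Case 4: $\mathbf G$ is $C_2$ or $F_4$ with $p=2$, or $G_2$ with
$p=3$.} Put $h=|\Phi|/|\Delta|$. By Lemma \ref{weights},
\begin{equation}\label{coxeter}
|H^1|\leq\Pi/|W^R|,\qquad\Pi^h\leq|W|/|W^R|.
\end{equation}
In these characteristics Steinberg's theorem can be refined by the special
isogeny (\S\S11--12 of \cite{St}). The nontrivial tensor factors then have
dimension $4$ for $C_2$, dimension $7$ or $27$ for $G_2$, and dimension
$26$, $246$ or $4096$ for $F_4$ (cf. \cite{Lu1}). With $j$ factors,
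$[\F_q:E]$ divides $j$, and it is odd for the Suzuki and Ree groups. This
gives the following table, in which $|T|\leq q^\tau$.
$$
\begin{array}{c|cccccc}
T&C_2&G_2&F_4&{}^2B_2&{}^2G_2&{}^2F_4\\ \hline
\tau&10&14&52&5&7&26\\
h&4&6&12&2&2&8\\
\text{small values of }\log_q|W|&4,\ 8&7&26&4&7&26\\
\text{lower bound for the others}&16&24&246&16&24&246
\end{array}
$$
For the modules in the last row,
$f/|H^1|\gg|W|^{1-1/h}q^{-\tau}\geq q$. It remains to consider the small
modules.

The modules of dimension $7$ and $26$ have zero weight spaces of dimension
$1$ and $2$ respectively. For $G_2$ and $F_4$, (\ref{coxeter}) therefore
gives $H^1=0$. For ${}^2F_4$ it gives $|H^1|\leq q$, while $f\gg q^4$ by
Lemma \ref{transfer}(1). For ${}^2G_2$, the involution in $R$ inverts
$\bar U_{\pm\gamma}$, and its $(-1)$-eigenspace on $W$ has order $q^4$. So
$\Pi\leq q^2$ and $|H^1|\leq q$, while $f\gg q^2$ by Lemma
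\ref{transfer}(1).

For $C_2$ we claim that $\Pi\leq q$. This is clear if $|W|=q^4$. If
$|W|=q^8$, then $|E|=q^{1/2}$, and the highest weight line is an
$R$-submodule of that order. So the modules $\bar U_\gamma$ do not account
for all of $W$, and $\Pi<q^2$, as claimed. Now $1<|H^1|\leq\Pi\leq q$.
Hence some $A_\gamma>1$, and $M\neq0$ for $L=L_\gamma$. Lemma
\ref{transfer}(2) gives $f\gg q|M_U|\geq q|E|$, which suffices.

For ${}^2B_2(q)$ with $q=2^{2a+1}$, the torus $R\cong\F_q^*$ acts on
$W=\F_q^4$ with exponents $\pm2^a$ and $\pm(1+2^a)$. Modulo $q-1$ these
are units with binary digit sums $1$, $2a$, $2$ and $2a-1$. So no two of
them are conjugate under $\Aut(\F_q)$, and $W$ is a multiplicity free
$\F_2R$-module. Thus $|H^1|\leq\Pi\leq q$, and the pair is exceptional.
\end{proof}

\begin{theorem}\label{simpleth}
Let $T$ be a nonabelian simple group of sufficiently large order, let $p$
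be any prime, and let $W$ be an irreducible $\F_pT$-module with
$H^1(T,W)\neq0$. Then either $(T,W)$ is exceptional, or
$$
f(T,W)\geq(\log|T|)^3\,|H^1(T,W)|.
$$
\end{theorem}

\begin{proof}
Since $T$ is perfect, $W$ is nontrivial. Guralnick and Hoffman \cite{GH}
proved that $|H^1|\leq|W|^{1/2}$ for every faithful irreducible module $W$
of a finite group. By Lemma \ref{flemma}(2) we may therefore assume that
$|W|\leq|T|^3$. In particular $\dim W\leq3\log_2|T|$.

Let $T$ be of Lie type. By the bounds of Landazuri and Seitz \cite{LaS},
the least degree of a nontrivial representation in cross characteristic
grows faster than $\log|T|$. So $p$ is the defining characteristic. Lemma
\ref{largerank} covers all but finitely many types, and Lemma
\ref{fixedtype} covers the others.

Let $T=A_n$. By a theorem of James \cite{Ja}, for large $n$ the only
nontrivial irreducible module of dimension less than $n(n-5)/4$ is the
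nontrivial composition factor of $\F_p^n$. So this is $W$. We have
$H^1(A_n,\F_p^n)=\Hom(A_{n-1},\F_p)=0$ and $|H^2(A_n,\F_p)|\leq2$. The
long exact sequences then show that $p$ divides $n$ and that
$|H^1(T,W)|\leq2p$. Every permutation with at least three fixed points
fixes a nonzero vector of $W\cong W^*$. So by Lemma \ref{flemma}(1),
$f(T,W)$ grows faster than every power of $n$.
\end{proof}

\section{Affine primitive groups}\label{affinesection}

In this section we pass from simple groups to an arbitrary affine
primitive group $P=V\rtimes H$. For such a group
$$
m^*(P)=|H^1(H,V)|,\qquad k^*(P)=f(H,V).
$$
The following reduction is due to Aschbacher and Scott (cf. Th. 3 of
\cite{AS}). We include the short proof.

\begin{lemma}\label{reduction}
Suppose that $H^1(H,V)\neq0$. Then $H$ has a unique minimal normal
subgroup $S=T_1\times\dots\times T_t$, with $T_i\cong T$ nonabelian
simple, and $V=\bigoplus_i[V,T_i]$. The group $N_H(T_1)$ acts irreducibly
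on $W=[V,T_1]$, through an almost simple group $X$ with socle $T$. If
$W_1$ is an irreducible $T$-submodule of $W$, then
$$
|H^1(H,V)|=|H^1(T,W)^X|\leq|H^1(T,W_1)|.
$$
\end{lemma}

\begin{proof}
We start with an observation. Let $B$ be a normal subgroup of a group $J$,
and let $Y$ be an irreducible $J$-module with $Y^B=0$ and
$H^1(J,Y)\neq0$. Then $C=C_J(B)$ acts trivially on $Y$. Indeed,
$H^1(J,Y)=H^1(B,Y)^J$. Since $Y$ is semisimple for $B$, the $C$-module
$H^1(B,Y)$ is a direct sum of modules $\Hom_B(Y_0,Y)$ with $Y_0$
irreducible. One of these has a nonzero $C$-fixed point. So $Y^C\neq0$,
and hence $Y^C=Y$.

Let $S$ be a minimal normal subgroup of $H$. Then $V^S=0$ and
$H^1(S,V)\neq0$, so $S$ is neither a $p$-group nor a $p'$-group. Thus $S$
is nonabelian, and $C_H(S)=1$ by the observation. Some irreducible
$S$-submodule of $V$ has nonzero $H^1$. Applying the observation with
$J=S$ shows that exactly one $T_i$ acts nontrivially on it. By Clifford's
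theorem, $V=\bigoplus_i[V,T_i]$ is induced from the irreducible
$N_H(T_1)$-module $W$.

Shapiro's lemma gives $H^1(H,V)=H^1(N_H(T_1),W)$. So $C_H(T_1)$ acts
trivially on $W$, again by the observation, and
$H^1(H,V)=H^1(T,W)^X=H^1(X,W)$. Finally $W$ embeds in the $X$-module
induced from $W_1$, and the quotient has no nonzero $T$-fixed point. Hence
$H^1(X,W)$ embeds in $H^1(T,W_1)$.
\end{proof}

\begin{theorem}\label{affineth}
Let $P$ be a nonsolvable affine primitive group of sufficiently large
order. Then either $m^*(P)\leq\frac23k^*(P)$, or $P\cong ASL_2(q)$ with
$q$ even and $m^*(P)=k^*(P)=q$.
\end{theorem}

\begin{proof}
If $H^1(H,V)=0$, we only need $k^*(P)\geq2$. If this fails, then $H$ acts
regularly on the nonzero vectors of $V^*$. By Zassenhaus' classification
of finite near-fields \cite{Za}, there are only three nonsolvable groups
of this kind.

Let $H^1(H,V)\neq0$, and use the notation of Lemma \ref{reduction}. Let
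$s$ be the number of $X$-orbits of irreducible characters of $W\rtimes T$
which are nontrivial on $W$. Then $s\geq f(T,W_1)/|\Out(T)|$. Counting
multisets of orbits for the normal subgroup $VS\cong(W\rtimes T)^t$, we
get
\begin{equation}\label{multiset}
k^*(P)\geq\binom{t+s}{t}-1.
\end{equation}
Since $p$ divides $|T|$, the order of $W$ and the number $m^*(P)$ are
bounded in terms of $|T|$. So if $|T|$ is bounded, then $t$ is large, and
we are done because $k^*(P)\geq t$.

We may now assume that $T$ is large. If $(T,W_1)$ is not exceptional, then
$k^*(P)\geq s$ suffices, by Theorem \ref{simpleth} and (S1).

Let $(T,W_1)$ be exceptional. Then $m^*(P)\leq q$ and
$|\Out(T)|=O(\log q)$. A Sylow $p$-subgroup $U$ of $T$ contains an element
$u$ with $C_T(u)\leq U$. So Lemma \ref{flemma} gives
$f(T,W)\geq|W_U|-1\geq q-1$, and $s$ is at least a constant multiple of
$q/\log q$. This settles three cases. If $t\geq2$, then
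$k^*(P)\geq s^2/2$ by (\ref{multiset}). If $W\neq W_1$, then
$|W_U|\geq q^2$, and $s\geq(q^2-1)/|\Out(T)|$. If $W=W_1$ and $X$ acts
nontrivially on $\End_T(W)=\F_q$, then it acts semilinearly, but not
linearly, on the line $H^1(T,W)$, and so $m^*(P)\leq q^{1/2}$.

In the remaining case $H=X$ acts $\F_q$-linearly on $V=W_1$. No nontrivial
field automorphism fixes this $\F_qT$-module, so either $X=T$, or $p=3$
and $X=PGL_2(q)$. If $p=3$, then $C_X(u)=U$, and
$$
k^*(P)\geq n_1+n_u\geq\frac{q^4-1}{q^3-q}+q-1\geq2q-1.
$$
If $X={}^2B_2(q)$, then a nonzero $U$-fixed vector of $V^*$ has stabilizer
$U$. Since $|Z(U)|=|U/Z(U)|=q$ and $U/Z(U)$ is abelian,
$k^*(P)\geq k(U)\geq2q-1$. Finally, if $X=SL_2(q)$ with $q$ even, then
$P=ASL_2(q)$, which was discussed in the introduction.
\end{proof}

\section{The conjecture for large groups}\label{mainsection}

In this section we combine Theorems \ref{nonabth} and \ref{affineth}.
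Three kinds of primitive quotients need extra characters: the small ones,
the solvable ones, and the groups $ASL_2(q)$. We give a lemma for each. By
the {\it image} of a character $\chi$ of $G$ we mean $G/\ker\chi$.

\begin{lemma}\label{small}
Let $n$ be the number of irreducible characters of $G$ whose image has at
least two minimal normal subgroups. For every $B$, the number of $K$ such
that $G/K$ is primitive, nonsolvable and of order at most $B$ is at most
$C_B\sqrt{n+1}$, where $C_B$ depends only on $B$.
\end{lemma}

\begin{proof}
Let $K_1\neq K_2$ be two such subgroups of the same index, and put
$\bar G=G/(K_1\cap K_2)$. This group has at least two minimal normal
subgroups, and its socle lies in the product of the socles of the $G/K_i$.
So the abelian part of its socle is a sum of at most two irreducible
modules. Each of them has dimension at least $2$ over its endomorphism
field, since the $G/K_i$ are nonsolvable. The abelian part of the socle is
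therefore generated by one conjugacy class. By Gasch\"utz's theorem
\cite{Ga}, such a group has a faithful irreducible character.

As $|\bar G|\leq B^2$, the number of pairs with a given intersection is
bounded in terms of $B$. There are at most $B$ possible indices, and the
lemma follows.
\end{proof}

\begin{lemma}\label{solv}
Let $G$ be nonsolvable, and let $D$ be the last term of its derived
series. Then $G$ has $k(G/D)$ irreducible characters whose images have a
nonabelian minimal normal subgroup, and at most one of which has a simple
image.
\end{lemma}

\begin{proof}
Choose $K$ maximal among the normal subgroups with $G/K$ nonsolvable. Then
$DK/K$ is a nonabelian minimal normal subgroup of $G/K$. Such a subgroup
always has a nonprincipal irreducible character which extends to the whole
group (Th. 2--4 and Lemma 5 of \cite{BCLP}). Let $\theta\in\Irr(G/K)$ be
such an extension.

By Gallagher's theorem (Cor. 6.17 of \cite{Is}), the characters
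$\theta\chi$ with $\chi\in\Irr(G/D)$ are distinct and irreducible. In each
of their images, $D$ maps onto a minimal normal subgroup isomorphic to
$DK/K$. If the image is simple, then the kernel is $C_G(D/(D\cap K))$ and
$D$ maps onto the whole image. The character is then determined by
$\theta|_D$.
\end{proof}

\begin{lemma}\label{crown}
Let $\eps>0$, and let $q$ be a power of $2$ which is large in terms of
$\eps$. Suppose that $G/C\cong SL_2(q)$. Let $a_C$ be the sum of the
numbers $k^*(G/K)$ over all $K\leq C$ with $G/K\cong ASL_2(q)$. Let $x_C$
be the number of $\chi\in\Irr(G)$ such that $\ker\chi\leq C$ and
$C/\ker\chi$ is either trivial or the sum of two natural $G/C$-modules.
Then $x_C\geq(2-\eps)\sqrt{a_C}$.
\end{lemma}

\begin{proof}
We may assume that $a_C>0$. Let $K_0$ be the intersection of the subgroups
$K$. The Galois twists of the natural module $V$ are isomorphic over
$\F_2$, so $C/K_0\cong V^j$ for some $j\geq1$. This module has
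$(q^j-1)/(q-1)$ maximal submodules.

Identify its dual with the $2\times j$ matrices over $\F_q$. The group
$SL_2(q)$ acts freely on the $(q^j-1)(q^j-q)$ matrices of rank $2$, and
each orbit induces a character counted by $x_C$. There are also $q$
characters with kernel $C$. Hence
$$
a_C\leq q\,\frac{q^j-1}{q-1},\qquad
x_C\geq q+\frac{(q^j-1)(q^{j-1}-1)}{q^2-1}.
$$
For $j=2$ these read $a_C\leq q^2+q$ and $x_C\geq2q-1$. For $j\neq2$ they
give $x_C\geq a_C/2$, and $a_C\geq q$ is large.
\end{proof}

\begin{theorem}\label{main}
For every $\eta>0$, every nonsolvable finite group $G$ of sufficiently
large order satisfies
$$
k(G)-m(G)\geq(2-\eta)\sqrt{k(G)}.
$$
The constant $2$ cannot be increased, even for perfect groups.
\end{theorem}

\begin{proof}
Fix $0<\eps<1/20$. Choose $B$ such that the following hold for nonsolvable
primitive groups $P$ with $|P|>B$. If the socle is nonabelian, then
$m^*(P)\leq\eps k^*(P)$. If $P$ is affine, then Theorem \ref{affineth}
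applies. If $P\cong ASL_2(q)$ with $q$ even, then Lemma \ref{crown}
applies to $q$. Call the groups of this last kind {\it tight}.

We divide $\Irr(G)$ into three sets. Let $I_0$ consist of the characters
with tight image. Let $I_1$ consist of the characters counted by the
numbers $x_C$, where $C$ runs over the preimages of the socles of the
tight quotients. Let $I_2$ be the rest. Denote the sizes of these sets by
$a$, $x$ and $y$.

A character in $I_1$ determines $C$, since $C/\ker\chi$ is the solvable
radical of its image. So Lemma \ref{crown} gives
\begin{equation}\label{xa}
x\geq(2-\eps)\sum_C\sqrt{a_C}\geq(2-\eps)\sqrt a.
\end{equation}
By Landau's theorem $k(G)=a+x+y$ tends to infinity with $|G|$. By
(\ref{xa}), so does $x+y$.

We now sum $m^*(G/K)$ over the primitive quotients. The tight ones
contribute exactly $a$. Those with nonabelian socle and order greater than
$B$ contribute at most $\eps(x+y)$. The characters counted in Lemma
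\ref{small} lie outside $I_0$. So the nonsolvable quotients of order at
most $B$ contribute $O_B(\sqrt{x+y})$, which is at most $\eps(x+y)$ when
$G$ is large.

There remain the solvable quotients, and the nonsolvable affine quotients
of order greater than $B$ which are not tight. Let $D$ be as in Lemma
\ref{solv}, put $k_0=k(G/D)$, and let $k_1$ be the number of characters
whose image is one of these affine quotients. By Lemma \ref{cores} and
Theorem \ref{affineth}, the remaining contribution is at most
$k_0-1+\frac23k_1$.

The $k_0$ characters of $G/D$, the $k_0$ characters of Lemma \ref{solv}
and the $k_1$ characters just defined are all different. Comparing images,
we see that none of them is in $I_0$ and at most one is in $I_1$. Thus
$y\geq2k_0-1+k_1$, and the remaining contribution is at most $\frac23y$.
Altogether
\begin{equation}\label{surplus}
k(G)-m(G)\geq(1-2\eps)x+\left(\tfrac13-2\eps\right)y.
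\end{equation}

If $x+y\geq\eps k(G)$, the right side is at least $\eps k(G)/5$, which
exceeds $2\sqrt{k(G)}$ for large $G$. Otherwise $a\geq(1-\eps)k(G)$, and
by (\ref{xa}) the right side is at least
$(1-2\eps)(2-\eps)\sqrt{(1-\eps)k(G)}$. Taking $\eps$ small proves the
inequality.

For the last statement let $G=(V\oplus V)\rtimes SL_2(q)$, where $q\geq4$
is even and $V$ is the natural module. This group is perfect. The matrices
of rank $0$, $1$ and $2$ in the dual of $V\oplus V$ account for $q+1$,
$q(q+1)$ and $q-1$ characters respectively, so $k(G)=q^2+3q$. There are
$q+1$ maximal submodules, so $m(G)=q(q+1)+m(SL_2(q))$. Hence
$k(G)-m(G)<2q<2\sqrt{k(G)}$.
\end{proof}

Together with Lemma \ref{cores}, this gives:

\begin{corollary}\label{agcor}
Up to isomorphism, all but finitely many finite groups satisfy
$m(G)<k(G)$. In particular $m(G)-k(G)$ is bounded above by an absolute
constant.
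\end{corollary}

\begin{remark}
The last example shows that $m(G)/k(G)$ can tend to $1$ along perfect
groups. The groups $ASL_2(q)$ are the only reason for this. If $G$ is
nonsolvable and has no quotient $ASL_2(q)$ with $q\geq4$ even, then
$a=x=0$, and (\ref{surplus}) gives $m(G)\leq(\frac23+o(1))k(G)$.
\end{remark}

\begin{remark}\label{left}
We have no explicit bound for the order of a possible exception in
Corollary \ref{agcor}. Our estimates are asymptotic, and so is (S3). To
remove the exceptions one would need, among other things, good explicit
bounds for $m(G)$ when $G$ is a group such as $E_8(q)$ with $q$ small.
\end{remark}

By Lemma \ref{cores}, Conjecture \ref{ag} would follow in full from the
following local statement:

\begin{conjecture}
Every primitive group $P$ satisfies $m^*(P)\leq k^*(P)$.
\end{conjecture}

The proof of Lemma \ref{cores} and Theorems \ref{nonabth} and
\ref{affineth} establish this for all but finitely many $P$.

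\end{document}
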